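\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\rm E}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cV}{{\cal V}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

\title{Correlation and Efficient Bilateral Trade without a Broker}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper asks when correlation overturns the Myerson--Satterthwaite theorem for a buyer and a seller who have no broker, so that the budget must balance at every profile of reports. Near an independent prior, the answer depends on two numbers: the average gain from an efficient trade, and the surplus of a competitive market with the same distributions of values and costs. If the first is larger, as it is whenever the two distributions coincide, exactly efficient trade is possible for smooth affiliated priors arbitrarily close to independence. If it is smaller, efficient trade is impossible for all nearby priors with these marginals, however large the payments. We also give a condition that is necessary and sufficient for efficient trade on an open and dense set of priors, and a formula for the largest gains from trade attainable as correlation vanishes.
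\end{abstract}

\section{Introduction}

This paper asks whether correlation between a buyer's value and a seller's cost allows them to trade efficiently when no third party absorbs gains and losses. We keep the requirements of Myerson and Satterthwaite (1983): Bayesian incentive compatibility, interim individual rationality, and a single payment from one trader to the other. We drop only independence. For some distributions of values and costs, including all identical ones, arbitrarily little correlation can make exactly efficient trade possible. For others, the impossibility theorem survives every small amount of correlation. We find the boundary between the two cases, and characterize efficient trade for generic priors.

The Myerson--Satterthwaite theorem is often regarded as a knife-edge result, because correlated information can be elicited by the side bets of Cr\'emer and McLean (1985, 1988). The known arguments, however, need someone to take the other side of each bet. McAfee and Reny (1992) restore efficient bargaining with an outside party who breaks even only in expectation. Matsushima (2007) and Kosenok and Severinov (2008) balance the budget ex post for generic priors on finite type spaces, but with three or more agents. With two traders, a bet that disciplines one is paid by the other, whose report also decides it. To our knowledge, it has remained open whether small correlation can restore efficiency in the original two-person problem, with positive densities on overlapping intervals.

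Our first main result answers this question. Let the value $v$ and the cost $c$ have distributions $F$ and $G$, and let $\E$ denote expectation under independence. Let
\[
W=\min_p\ \big\{\E(v-p)^+ +\E(p-c)^+\big\}
\]
be the surplus of a competitive market with a unit mass of buyers and a unit mass of sellers. If
\[
\E[\,v-c\mid v\ge c\,]>W,
\]
then efficient trade is possible on an open set of priors with marginals $F$ and $G$, and this set contains smooth, strictly affiliated priors arbitrarily close to independence. If the inequality is strictly reversed, then efficient trade is impossible for every prior with these marginals that is close to independence in total variation. The same comparison gives the largest gains attainable as correlation vanishes: the least valuable trades are dropped until the average gain per trade reaches $W$.

Our second main result concerns priors that need not be close to independence. We define a class of pairs of deviations, called cross-matchings, under which the two traders' payments cancel. A profitable cross-matching rules out efficient trade. We show that on an open and dense set of continuously differentiable priors, this is the only obstacle. When $F=G$, possibility and impossibility each hold on a nonempty open set.

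The positive results come from a way of constructing side bets that balance. A bet designed for one trader determines a square matrix. One payment rule can deliver a given bet to each trader, under a suitable prior, if the buyer's matrix is similar to the negative transpose of the seller's. This appears to require that all eigenvalues match. We show that only the traces need to match. By conceding large rents to a very small set of types, the designer can relocate the eigenvalues while keeping their sum fixed. The remaining condition on traces is a comparison of surplus with rents.

Several earlier papers study two agents with dependent information. Gresik (1991) considers efficient bilateral trade with discrete types. Kosmopoulou and Williams (1998) show that inefficiency is robust to small dependence when transfers are restricted; our negative result puts no bound on transfers. With finitely many types, d'Aspremont, Cr\'emer and G\'erard-Varet (1990) find an open set of beliefs for which two agents have no efficient balanced mechanism, in contrast with three or more. Kattwinkel et al.\ (2022) study two agents with opposed, type-independent preferences, and show that richer correlation shrinks the set of incentive compatible mechanisms. Our traders have opposed preferences over the payment but not over the allocation, and correlation can help them.

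The idea behind our necessary condition is not new. That balanced transfers cannot deter deviations with the same statistical effect underlies the identifiability condition of Kosenok and Severinov (2008) and the analysis of partnerships in Rahman and Obara (2010). With finitely many types, conditions of this kind follow from linear programming duality. Our contributions are exact implementation with a continuum of types and the explicit threshold.

A separate literature approximates efficiency. Liu et al.\ (2026) show that half of the first-best gains is attainable under independence, and Dobzinski and Shaulker (2024) give welfare guarantees under arbitrary correlation. The number $W$ also appears in Le, H\"am\"al\"ainen and Barilla (2026), as the smallest worst-case deficit of an efficient dominant-strategy mechanism with independent types and interim participation.

Section 2 contains the model and two perturbation lemmas. Section 3 gives an explicit solution for uniform marginals. Section 4 proves the necessary and the sufficient condition, and applies them near independence. Section 5 treats generic priors. Section 6 derives the limit of the second best and discusses the scope of the results.

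\section{Set-up and Preliminaries}

We first describe the trading problem, and then record how strict incentives respond to small perturbations.

\subsection{Set-up and Implementation Notions}

The buyer's value $v$ lies in $I_B$ and the seller's cost $c$ lies in $I_S$. These are compact intervals whose interiors intersect. The marginal distributions $F$ and $G$ are fixed, and have continuous, strictly positive densities $f$ and $g$ on these intervals. A \emph{prior} is a strictly positive $C^1$ function $\pi$ on $I_B\times I_S$ such that
\[
\int\pi(v,c)\,dG(c)=\int\pi(v,c)\,dF(v)=1\qquad\forall v,c.
\]
The joint density of types is $\pi(v,c)f(v)g(c)$, so $\pi=1$ is independence. The set $\cP$ of priors carries the $C^1$ topology. A smooth prior is \emph{strictly affiliated} if $\partial^2\log\pi/\partial v\partial c>0$. A function has \emph{zero marginals} if its integral in $v$ against $F$ and its integral in $c$ against $G$ both vanish identically. The symbol $\E$ always refers to $F\otimes G$.

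A \emph{mechanism} consists of Borel functions $x(v,c)\in[0,1]$, the probability of trade, and $m(v,c)\in\R$, the payment from the buyer to the seller. We require only that $m$ be integrable, jointly and in each variable. The interim payoffs of a buyer of type $v$ who reports $w$, and of a seller of type $c$ who reports $d$, are
\begin{equation}\label{payoffs}
\begin{aligned}
u_B(v,w)&=\int[\,v\,x(w,c)-m(w,c)\,]\,\pi(v,c)\,dG(c),\\
u_S(c,d)&=\int[\,m(v,d)-c\,x(v,d)\,]\,\pi(v,c)\,dF(v).
\end{aligned}
\end{equation}
We call any function of one trader's type and report a \emph{kernel}. The gains from trade are
\[
\Gamma(\pi,x)=\E[(v-c)\,x\,\pi]=\int u_B(v,v)\,dF+\int u_S(c,c)\,dG.
\]
For $\tau\ge0$, let $x_\tau={\bf 1}\{v-c\ge\tau\}$.

\begin{definition}
The rule $x$ is \emph{implementable} at $\pi$ if there is a payment $m$ such that
\[
u_i(t,t)\ge\max\{0,u_i(t,w)\}\qquad\forall t,w\in I_i,\quad i=B,S.
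\]
\emph{Efficient trade is possible} at $\pi$ if $x_0$ is implementable at $\pi$.
\end{definition}

Our positive results deliver more. A kernel $u$ is \emph{strict} if, for some $\kappa>0$,
\[
u(t,t)\ge\kappa\quad\mbox{and}\quad u(t,t)-u(t,w)\ge\kappa(t-w)^2\qquad\forall t,w.
\]
A payment is \emph{simple} if it is a finite sum of products $a(v)b(c)$ of Lipschitz functions.

\begin{definition}
The rule $x_\tau$ is \emph{strictly implementable} at $\pi$ if some simple payment makes both $u_B$ and $u_S$ strict.
\end{definition}

Finally, let $p$ be the market-clearing price, and write $\mu=1-F(p)=G(p)$. The overlap of the supports gives $0<\mu<1$. The competitive surplus is
\[
W=\E(v-p)^++\E(p-c)^+=\int_{\R}\min\{1-F(y),G(y)\}\,dy.
\]

\subsection{Perturbing Strict Incentives}

Let $\Delta$ be a kernel on $I\times I$. Define $\|\Delta\|$ as the infimum of the numbers $k$ such that $|\Delta|\le k$ and, for some Borel function $\Delta'$,
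\[
\Delta(t,w)-\Delta(t,w')=\int_{w'}^w\Delta'(t,y)\,dy,\qquad |\Delta'|\le k,\qquad |\Delta'(t,y)-\Delta'(t',y)|\le k|t-t'|.
\]
This norm is subadditive. The norm of a product $\phi(t)\psi(w)$ is at most the product of the Lipschitz norms (supremum plus Lipschitz constant) of its factors.

We use the following estimate repeatedly. Fix $x_\tau$ and a simple payment, and let $\Delta_B^h$ and $\Delta_S^h$ be the kernels obtained by putting a $C^1$ function $h$ in place of $\pi$ in (\ref{payoffs}). Then
\begin{equation}\label{estimate}
\|\Delta_i^h\|\le\mbox{const}\cdot\|h\|_{C^1}.
\end{equation}
For the payment terms this follows from the bound on products. For the buyer's allocation term, take $\Delta'(v,y)=v\,h(v,y-\tau)\,g(y-\tau)$, read as zero when $y-\tau\notin I_S$. The seller's term is analogous.

The next lemma corrects a perturbation by a fee that depends only on the trader's own report. As in d'Aspremont and G\'erard-Varet (1979), such a fee can be paid to the other trader without affecting that trader's choice of report.

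\begin{lemma}\label{fee}
Let $u$ be strict. For all sufficiently small $\delta>0$ and every kernel $\Delta$ with $\|\Delta\|<\delta$, there is a Lipschitz function $a$ with $|a|\le\delta|I|$ such that $u(t,w)+\Delta(t,w)-a(w)$ is strict, with a constant $\kappa$ that depends only on $u$.
\end{lemma}

\begin{proof}
Set $a(w)=\int_{\min I}^w\Delta'(y,y)\,dy$. Then
\[
\big|\Delta(t,w)-a(w)-\Delta(t,t)+a(t)\big|
=\Big|\int_t^w[\Delta'(t,y)-\Delta'(y,y)]\,dy\Big|\le\frac{\delta}{2}(t-w)^2,
\]
and $|\Delta(t,t)-a(t)|\le\delta(1+|I|)$. For small $\delta$, half of the constant of $u$ therefore works.
\end{proof}

\begin{lemma}\label{limit}
Let $\pi_n$ be priors and $m_n$ simple payments. If the payoff kernels of $(x_\tau,m_n)$ at $\pi_n$ converge in $\|\cdot\|$ to strict kernels, then $x_\tau$ is strictly implementable at $\pi_n$ for all large $n$. In particular, the set of priors at which $x_\tau$ is strictly implementable is open.
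\end{lemma}

\begin{proof}
Apply Lemma \ref{fee} to each trader, and add $a_B(v)-a_S(c)$ to $m_n$. Each fee changes the other trader's kernel by a function of that trader's type alone, which tends to zero uniformly. So both kernels are strict for large $n$. For the last claim, hold the payment fixed and use (\ref{estimate}).
\end{proof}

\section{Leading Example}

Let $F$ and $G$ be uniform on $[0,1]$. Under independence, the first-best gains are $1/6$ and the best mechanism attains $9/64$ (Myerson and Satterthwaite (1983)). We show that a small amount of correlation and a cubic side payment remove the loss.

Use the coordinates $s=v-\frac12$ and $t=\frac12-c$, each uniform on $[-\frac12,\frac12]$. Trade is efficient when $s+t\ge0$. Define
\[
q(s)=s^2-\tfrac1{12},\qquad \gamma(s)=\frac{3s}{1+12s^2},\qquad \zeta(s)=s\gamma(s)-a,
\]
where $a=\E[s\gamma(s)]>0$. Let $b=\E[\zeta(s)q(s)]$. This is positive, because $\zeta$ and $q$ have mean zero and are strictly increasing in $|s|$. Now set
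\[
h(s,t)=\frac{\gamma(s)\gamma(t)}{a}+\frac{2\zeta(s)\zeta(t)}{b},\qquad \rho(s,t)=s\,q(t)-t\,q(s).
\]
Both functions have zero marginals. Since $\gamma$ is odd, and $q$ and $\zeta$ are even,
\[
\int\rho(w,t)\,h(s,t)\,dt=2\zeta(s)w-\gamma(s)q(w).
\]

Take the prior $1+\varepsilon h$ and the payment
\[
m_\varepsilon(s,t)=\frac14+\frac{s+t}2+k(s)-k(t)+\frac{\rho(s,t)}{\varepsilon},\qquad k(s)=\frac{q(s)}2+2as.
\]
By (\ref{estimate}), as $\varepsilon\to0$ the buyer's kernel converges in $\|\cdot\|$ to
\[
s\big(w+\tfrac12\big)-k(w)-2\zeta(s)w+\gamma(s)q(w)
=\tfrac12\big(s+\tfrac14\big)^2+\tfrac1{96}-\big(\tfrac12-\gamma(s)\big)(s-w)^2.
\]
This kernel is strict, because $\gamma\le\sqrt3/4<1/2$. Since $h$ is symmetric and $\rho$ is antisymmetric, the seller's kernel has the same limit. Lemma \ref{limit} now gives the following.

\begin{proposition}
With uniform marginals, efficient trade is possible at the prior $1+\varepsilon h$ for every sufficiently small $\varepsilon>0$.
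\end{proposition}

To see what must be arranged in general, think of $h$ and $\rho$ as matrices. The buyer's expected side payments are $h\rho^\top$, and the seller's expected receipts are $h^\top\rho$. These have the same nonzero eigenvalues, so the two traders' bets cannot be designed separately. In the example, symmetry takes care of this restriction.

For other marginals there is an obstacle that small correlation cannot remove. Let $\eta$ be small. Let $F$ be within $\eta$ in total variation of the uniform distribution on $[\eta,2\eta]\cup[1-\eta,1]$, and $G$ within $\eta$ of the uniform distribution on $[0,\eta]\cup[1-2\eta,1-\eta]$. Under independence, trade is efficient with probability about $3/4$, and the first-best gains are about $1/4$. Consider the deviation in which a high-value buyer reports a fresh draw from $F$ and a low-value buyer stays out. Consider also the deviation in which a low-cost seller reports a fresh draw from $G$ and a high-cost seller stays out. The expected payments under these two deviations cancel. Their payoffs sum to about $3/8$, which is more than the surplus available. We show next that a version of this argument works at all nearby priors.

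\section{Efficient Trade}

We now return to general marginals. We give a necessary condition for implementation and then a sufficient condition, and show that the two meet at independence.

\begin{definition}
A \emph{cross-matching} at $\pi$ is a bounded Borel function $K$ on $I_B\times I_S$ such that $\int K(v,c)\,dG(c)\le1$ for all $v$, $\int K(v,c)\,dF(v)\le1$ for all $c$, and the functions
\[
P(v,w)=\int K(v,c)\,\pi(w,c)\,dG(c),\qquad Q(c,d)=\int K(v,c)\,\pi(v,d)\,dF(v)
\]
are nonnegative. Its \emph{payoff} under the rule $x$ is
\[
J(\pi,x,K)=\int(v-c)\,K(v,c)\,\pi(v,d)\,\pi(w,c)\,x(w,d)\,dF(v)\,dG(c)\,dF(w)\,dG(d).
\]
\end{definition}

When $K\ge0$, it is a partial matching of buyer types with seller types. A matched trader reports a draw from the belief of the partner type, and an unmatched trader stays out. We also allow $K$ to take negative values, provided the reporting densities $P$ and $Q$ do not.

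\begin{theorem}\label{necessary}
If $x$ is implementable at $\pi$, then $J(\pi,x,K)\le\Gamma(\pi,x)$ for every cross-matching $K$ at $\pi$.
\end{theorem}

\begin{proof}
We have $\int P(v,w)\,dF(w)=\int K(v,c)\,dG(c)\le1$, and similarly for $Q$. Hence
\[
u_B(v,v)\ge\int P(v,w)\,u_B(v,w)\,dF(w),\qquad u_S(c,c)\ge\int Q(c,d)\,u_S(c,d)\,dG(d).
\]
Integrate over types and add. The left sides sum to $\Gamma(\pi,x)$. Under either deviation, the reported profile $(w,d)$ has density
\[
\iint K(v,c)\,\pi(v,d)\,\pi(w,c)\,dF(v)\,dG(c)
\]
with respect to $F\otimes G$. So the payments on the right cancel, and what remains is $J(\pi,x,K)$.
\end{proof}

For the sufficient condition, we first work with one trader. Let $I$ be the type interval, $H$ the marginal distribution, and $\ip{\phi}{\psi}=\int\phi\psi\,dH$. Fix a kernel $u$ that is a finite sum of products of a smooth function of the type and a Lipschitz function of the report. Fix also a finite-dimensional space $\cE$ of smooth functions on $I$ that contains the constants. The set $\cE^+=\{e\in\cE:e\ge0,\ \ip{e}{1}\le1\}$ is compact and convex. Define
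\[
R(t)=\max_{e\in\cE^+}\ip{u(t,\cdot)}{e},\qquad r(u,\cE)=\int R\,dH.
\]
The function $R$ is continuous and nonnegative. The number $r(u,\cE)$ is the rent of a trader who may stay out, or may draw a report from any density in $\cE$.

Fix $\sigma>0$. Call a kernel $\tilde u$ \emph{admissible} if there is a Lipschitz fee $a$ such that
\[
\max_{e\in\cE^+}|\ip{a}{e}|<\sigma\quad\mbox{and}\quad \tilde u(t,w)-a(w)-\sigma\ \mbox{ is strict}.
\]
Three operations preserve admissibility:
\begin{enumerate}[({A}1)]
\item adding a kernel of sufficiently small norm, by Lemma \ref{fee};
\item adding a Lipschitz function of the report that is orthogonal to $\cE$;
\item subtracting a kernel $T$ with $T(t,t)\le\min\{0,T(t,w)\}$ for all $t,w$.
\end{enumerate}

\begin{definition}
A \emph{bet of size} $n$ is a pair of functions $\phi,\psi:I\to\R^n$ such that $\phi$ is smooth, $\psi$ is Lipschitz with components orthogonal to $\cE$, and $u(t,w)-\phi(t)\cdot\psi(w)$ is admissible. Its \emph{matrix} is $\int\psi\phi^\top dH$. The set of matrices of bets of size $n$ is denoted $\cM_n$.
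\end{definition}

Later, $\phi$ will describe how beliefs vary with the type, and $\psi$ how stakes vary with the report. A \emph{dual} of $\phi$ is a smooth function $\phi^*:I\to\R^n$ with components orthogonal to $\cE$ such that $\int\phi^*\phi^\top dH=\Id$.

\begin{lemma}\label{open}
The set $\cM_n$ is open and invariant under similarity. Each of its elements is the matrix of a bet in which $\phi$ has mean zero and has a dual.
\end{lemma}

\begin{proof}
Let $(\phi,\psi)$ be a bet with matrix $M$. For invertible $C$, the pair $(C^\top\phi,C^{-1}\psi)$ is a bet with matrix $C^{-1}MC$. By (A2), adding constants to $\phi$ gives a bet with the same matrix, so we may take $\phi$ to have mean zero.

Choose a smooth $\xi:I\to\R^n$ whose components are orthonormal, and orthogonal to $\cE$ and to all components of $\phi$ and $\psi$. By (A1), $(\phi+s\xi,\psi)$ is a bet for small $s>0$. Its matrix is $M$, and $\xi/s$ is a dual of $\phi+s\xi$. Finally, if $\phi$ has a dual, then by (A1) the pair $(\phi,\psi+C\phi^*)$ is a bet for every small matrix $C$. Its matrix is $M+C$.
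\end{proof}

The next lemma shows which traces are available.

\begin{lemma}\label{trace}
If $\theta<\int u(t,t)\,dH-r(u,\cE)-\sigma$, then there is a bet whose matrix has trace $\theta$.
\end{lemma}

\begin{proof}
Choose a smooth function $U>R+\sigma$ with $\int U\,dH=\int u(t,t)\,dH-\theta$. For each $t$, define a linear functional on $\cE$ by $L_t(e)=\ip{U(t)-u(t,\cdot)}{e}$. Since $U>R$, we have $L_t(e)>0$ for every nonzero $e\ge0$ in $\cE$. We claim that there is a kernel $\Omega>0$, a finite sum of products of smooth functions, such that
\begin{equation}\label{moments}
\int(t-w)^2\,\Omega(t,w)\,e(w)\,dH(w)=L_t(e)\qquad\forall t\in I,\ \forall e\in\cE.
\end{equation}

Fix $t_0$. The functionals $e\mapsto\ip{(t_0-\cdot)^2b}{e}$, for smooth $b>0$, form a convex cone. Suppose $L_{t_0}$ is not in this cone. By separation, there is a nonzero $e\in\cE$ with $\ip{(t_0-\cdot)^2b}{e}\ge0\ge L_{t_0}(e)$ for all such $b$. The first inequality forces $e\ge0$, which contradicts the second. So some $b>0$ represents $L_{t_0}$.

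For each $t$, the form $\ip{(t-\cdot)^2e}{e'}$ is positive definite on $\cE$. Hence there is a unique $q_t\in\cE$ with $\ip{(t-\cdot)^2(b+q_t)}{e}=L_t(e)$ for all $e\in\cE$. It depends smoothly on $t$, and $q_{t_0}=0$. Thus $b+q_t>0$ for $t$ near $t_0$. A finite smooth partition of unity in $t$ combines these local solutions, and proves the claim.

Now let $T(t,w)=u(t,w)-U(t)+(t-w)^2\Omega(t,w)$, and write $T(t,w)=\phi(t)\cdot\psi(w)$ with $\phi$ smooth and $\psi$ Lipschitz. By (\ref{moments}), $T(t,\cdot)$ is orthogonal to $\cE$ for all $t$. So we may project the components of $\psi$ onto $\cE^\perp$ without changing $T$. The kernel $u-T-\sigma=U(t)-\sigma-(t-w)^2\Omega(t,w)$ is strict, so $(\phi,\psi)$ is a bet. The trace of its matrix is $\int T(t,t)\,dH=\theta$.
\end{proof}

The following lemma is the main step. It adds terms that involve only a small set of types, and uses them to relocate all the eigenvalues.

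\begin{lemma}\label{spectrum}
Suppose some bet has a matrix with trace $\theta$. Then for every sufficiently large even $n$, the set $\cM_{2n}$ contains a matrix with characteristic polynomial $z^n(z-\theta/n)^n$.
\end{lemma}

\begin{proof}
\emph{Step 1: a convenient bet.} Append components $(\phi_j,\psi_j)=(1,0)$ until the given bet has size $n/2$, and add constants to make every $\phi_j$ strictly positive. Let $\omega:I\to[0,1]$ be smooth, and equal to $0$, $\frac12$ and $1$ on three subintervals. Replace $(\phi,\psi)$ by $((\omega\phi,(1-\omega)\phi),(\psi,\psi))$. This changes neither the kernel $\phi(t)\cdot\psi(w)$ nor the trace. Then perturb as in Lemma \ref{open}, with $\xi$ supported where $\omega=\frac12$. We obtain a bet $(\phi,\psi)$ of size $n$, with a dual $\phi^*$ and a matrix $M$ of trace $\theta$, in which each $\phi_j$ is nonnegative and vanishes on some interval.

\emph{Step 2: a small set of types.} For small $\eta>0$, choose smooth functions $\beta_j\ge0$ and $\chi_j,\zeta:I\to[0,1]$, for $j=1,\dots,n$, such that:
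\begin{itemize}
\item the $\chi_j$ have disjoint supports, and $\phi_j=0$ on the support of $\chi_j$;
\item $\ip{\beta_j}{1}=1$, and $\chi_j=1$ on the support of $\beta_j$;
\item $\zeta=1$ on the support of every $\chi_j$, and $\ip{\zeta}{1}\le\eta$.
\end{itemize}
Write $\nu=\sum_j\ip{\chi_j}{1}\le\eta$. Let $\cV=\cE\oplus\mbox{span}\{\phi_1,\dots,\phi_n\}$. The sum is direct, and the $\phi_j$ are independent, because $\phi$ has a dual. Let $\Pi$ be the orthogonal projection onto $\cV$. Since each $\beta_j$ is a probability density, the functions $\Pi\beta_j$ lie in a bounded subset of $\cV$ that does not depend on $\eta$. We can therefore fix $\delta>0$, independently of $\eta$, so that the norm of $\delta\,\phi(t)\cdot(\Pi\beta)(w)$ is less than half the tolerance in (A1) for $u-\phi\cdot\psi$.

For a constant $k>0$ and a function $q\in\cV^n$, both chosen below, put
\[
\tilde\psi=\psi+\delta(\beta-\Pi\beta)+\frac{k\nu}{n}\phi^*,\qquad \ell_j=(1-\zeta)q_j-k\zeta.
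\]
The new bet will be $((\phi,\chi),(\tilde\psi,\ell))$. Three blocks of its matrix do not depend on $q$. For fixed $k$, as $\eta\to0$,
\begin{align*}
M_{11}&=\int\tilde\psi\phi^\top dH=M+\frac{k\nu}{n}\Id,\\
M_{12}&=\int\tilde\psi\chi^\top dH=\delta\,\Id+O(\eta),\\
M_{22}&=\int\ell\chi^\top dH=\big(-k\ip{\chi_l}{1}\big)_{j,l}=O(\eta).
\end{align*}
In particular, $M_{12}$ is invertible for small $\eta$, and the traces of $M_{11}$ and $M_{22}$ sum to $\theta$.

\emph{Step 3: the fourth block.} The matrix $X=M_{11}+M_{12}M_{22}M_{12}^{-1}$ has trace $\theta$. There is an orthonormal basis in which all its diagonal entries equal $\theta/n$.\footnote{This is standard; see Fillmore (1969). The intermediate value theorem gives a unit vector $y$ with $y^\top Xy=\theta/n$, and one then argues by induction on its orthogonal complement.} Let $A$ be the upper triangular part of $X$ in that basis, diagonal included. All eigenvalues of $A$ equal $\theta/n$, the matrix $X-A$ is nilpotent, and $|A|\le|X|$ in the Frobenius norm. Define
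\[
Z=M_{12}^{-1}(A-M_{11}),\qquad M_{21}=ZA-M_{22}Z.
\]
Then
\[
\begin{pmatrix}M_{11}&M_{12}\\ M_{21}&M_{22}\end{pmatrix}
\begin{pmatrix}\Id&0\\ Z&\Id\end{pmatrix}
=
\begin{pmatrix}\Id&0\\ Z&\Id\end{pmatrix}
\begin{pmatrix}A&M_{12}\\ 0&M_{22}-ZM_{12}\end{pmatrix},
\]
and $M_{22}-ZM_{12}=M_{12}^{-1}(X-A)M_{12}$ is nilpotent. So the block matrix on the left has the required characteristic polynomial. Moreover, $\limsup_{\eta\to0}|M_{21}|\le2|M|^2/\delta$, whatever the value of $k$.

\emph{Step 4: choosing $q$ and $k$.} As $\eta\to0$, the form $\ip{(1-\zeta)y}{y'}$ on $\cV$ converges to the inner product. So for small $\eta$ there is a unique $q\in\cV^n$ such that $\ell$ is orthogonal to $\cE$ and $\int\ell\phi^\top dH=M_{21}$. The term $k\zeta$ contributes $O(\eta)$ to these linear equations. By the bound on $M_{21}$, there is thus a constant $k_0$, independent of $k$, with $\limsup_{\eta\to0}\max_{j,t}|q_j(t)|\le k_0$. Fix $k>k_0$, and then take $\eta$ small. Each $\ell_j$ is then at least $-k$ everywhere, and equals $-k$ on the support of $\chi_j$.

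It remains to check admissibility. We have
\[
u-\phi(t)\cdot\tilde\psi(w)-\chi(t)\cdot\ell(w)
=\big[u-\phi(t)\cdot\psi(w)\big]+\phi(t)\cdot\Big(\delta\,\Pi\beta-\frac{k\nu}{n}\phi^*\Big)(w)-T(t,w),
\]
where $T(t,w)=\delta\,\phi(t)\cdot\beta(w)+\chi(t)\cdot\ell(w)$. For small $\eta$, the middle term is covered by (A1). The first term of $T$ is nonnegative and vanishes when $w=t$. Hence $T(t,t)=-k\sum_j\chi_j(t)\le\min\{0,T(t,w)\}$, and (A3) applies.
\end{proof}

We now combine a bet for each trader into one payment. Write $\cE_B\otimes\cE_S$ for the span of the products $e(v)e'(c)$ with $e\in\cE_B$ and $e'\in\cE_S$.

\begin{theorem}\label{sufficient}
Let $\cE_B$ and $\cE_S$ be finite-dimensional spaces of smooth functions on $I_B$ and $I_S$ that contain the constants, and let $\pi\in\cE_B\otimes\cE_S$ be a prior. Suppose that for some simple payment $m_0$, the payoff kernels of $(x_\tau,m_0)$ at $\pi$ satisfy
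\[
r(u_B,\cE_B)+r(u_S,\cE_S)<\Gamma(\pi,x_\tau).
\]
Then there is a smooth $h$ with zero marginals that has the following property. For every $h'\in\cE_B\otimes\cE_S$ with zero marginals, $x_\tau$ is strictly implementable at $\pi+\varepsilon(h+h')$ for all sufficiently small $\varepsilon>0$.
\end{theorem}

\begin{proof}
Since $\pi\in\cE_B\otimes\cE_S$, the kernels $u_B$ and $u_S$ have the product form assumed above. Their diagonal integrals sum to $\Gamma(\pi,x_\tau)$. So we can choose $\sigma>0$ and $\theta$ such that Lemma \ref{trace} applies to the buyer with $\theta$ and to the seller with $-\theta$. Apply Lemma \ref{spectrum} to both traders with the same $n$.

The two resulting matrices have real eigenvalues, so they are similar over $\R$ to triangular matrices. We can take their diagonals to be $D_0$ and $-D_0$, where $D_0=\mbox{diag}(\theta/n,\dots,\theta/n,0,\dots,0)$. Let $D$ be a diagonal matrix with distinct entries, close to $D_0$. By Lemma \ref{open}, we may replace the two diagonals by $D$ and $-D$, and then diagonalize. This gives bets $(\phi_B,\psi_B)$ and $(\phi_S,\psi_S)$ with
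\[
\int\psi_B\phi_B^\top\,dF=D,\qquad\int\psi_S\phi_S^\top\,dG=-D,
\]
in which each $\phi_i$ has mean zero and has a dual. Let $a_B$ and $a_S$ be the fees that establish admissibility.

Define $h(v,c)=\phi_B(v)\cdot\phi_S(c)$ and
\[
\rho(v,c)=\psi_B(v)\cdot\phi_S^*(c)-\phi_B^*(v)\cdot\psi_S(c)-\phi_B^*(v)\cdot D\phi_S^*(c).
\]
Then $\rho(v,\cdot)$ is orthogonal to $\cE_S$, $\rho(\cdot,c)$ is orthogonal to $\cE_B$, and
\[
\int\rho(w,c)\,\phi_S(c)\,dG(c)=\psi_B(w),\qquad\int\rho(v,d)\,\phi_B(v)\,dF(v)=-\psi_S(d).
\]
For small $\varepsilon$, the function $\pi+\varepsilon(h+h')$ is a prior. At this prior, use the simple payment
\[
m_\varepsilon(v,c)=m_0(v,c)+a_B(v)-a_S(c)+\rho(v,c)/\varepsilon.
\]
In (\ref{payoffs}), the term $\rho/\varepsilon$ integrates to zero against $\pi+\varepsilon h'$. So by (\ref{estimate}), the payoff kernels converge in $\|\cdot\|$ to
\begin{align*}
&u_B(v,w)-\phi_B(v)\cdot\psi_B(w)-a_B(w)+\int a_S(c)\,\pi(v,c)\,dG(c),\\
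&u_S(c,d)-\phi_S(c)\cdot\psi_S(d)-a_S(d)+\int a_B(v)\,\pi(v,c)\,dF(v).
\end{align*}
In each line, the last term does not depend on the report. It exceeds $-\sigma$, because $\pi(v,\cdot)\in\cE_S^+$ and $\pi(\cdot,c)\in\cE_B^+$. Both limits are therefore strict, and Lemma \ref{limit} completes the proof.
\end{proof}

At independence, the necessary condition and the sufficient condition reduce to the same comparison.

\begin{theorem}\label{local}
\begin{enumerate}[(i)]
\item There is a constant $C$, depending only on $F$ and $G$, such that if $x$ is implementable at $\pi$, then $\E[(v-c-W)x]\ge-C\,\E|\pi-1|$.
\item If $\E[(v-c-W)x_\tau]>0$, then there is a smooth $h$ such that, for all sufficiently small $\varepsilon>0$, the function $1+\varepsilon h$ is a strictly affiliated prior at which $x_\tau$ is strictly implementable.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), let $K(v,c)={\bf 1}\{v>p\}{\bf 1}\{c<p\}/\mu$. This is a cross-matching at every prior, and $J(1,x,K)=W\,\E x$. The integral of $|\pi(v,d)\pi(w,c)-1|$ over all four variables is at most $2\E|\pi-1|$. So $J(\pi,x,K)$ and $\Gamma(\pi,x)$ differ from their values at $\pi=1$ by at most a constant multiple of $\E|\pi-1|$, uniformly in $x$. The claim follows from Theorem \ref{necessary}.

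For (ii), write $\bar x=\E x_\tau$ and $x_B(w)=\int x_\tau(w,c)\,dG(c)$. The hypothesis says that $\bar xW<\Gamma(1,x_\tau)$. Let $b$ bound the absolute value of all types. For $i=B,S$, let $e_i(t)=\exp(N(t-\max I_i))$, let $\mu_i$ be its mean, and let $\cE_i=\mbox{span}\{1,e_i\}$. Since the densities are continuous and positive, $\mu_i\to0$ and $\ip{e_i}{e_i}/\mu_i\to\frac12$ as $N\to\infty$. At $\pi=1$, take
\[
m_0(v,c)=p\bar x+4b\,(e_B(v)-\mu_B)-4b\,(e_S(c)-\mu_S).
\]

Every probability density in $\cE_B$ has the form $1+s(e_B/\mu_B-1)$. Nonnegativity at the highest type gives $s\ge-\mu_B/(1-\mu_B)$. A buyer of type $v$ who reports according to this density obtains
\[
\bar x(v-p)+s\left[v\Big(\frac{\ip{x_B}{e_B}}{\mu_B}-\bar x\Big)-4b\Big(\frac{\ip{e_B}{e_B}}{\mu_B}-\mu_B\Big)\right].
\]
For large $N$, the bracket lies in $[-4b,0]$ for all $v$. Hence
\[
r(u_B,\cE_B)\le\bar x\,\E(v-p)^++\frac{4b\mu_B}{1-\mu_B}.
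\]
The same calculation gives $r(u_S,\cE_S)\le\bar x\,\E(p-c)^++4b\mu_S/(1-\mu_S)$. The sum of these bounds tends to $\bar xW$, so Theorem \ref{sufficient} applies for large $N$.

Let $h_0$ be the function it provides. Set $h=h_0+\lambda(e_B-\mu_B)(e_S-\mu_S)$, with $\lambda$ so large that the cross partial $h_{vc}$ is positive everywhere. By Theorem \ref{sufficient}, $x_\tau$ is strictly implementable at $1+\varepsilon h$ for small $\varepsilon$. The cross partial of $\log(1+\varepsilon h)$ is $\varepsilon h_{vc}+O(\varepsilon^2)$, which is positive for small $\varepsilon$.
\end{proof}

\begin{corollary}\label{threshold}
\begin{enumerate}[(i)]
\item If $\E[v-c\mid v\ge c]>W$, then efficient trade is possible on an open set of priors. This set contains smooth, strictly affiliated priors arbitrarily close to independence in every $C^k$ norm.
\item If $\E[v-c\mid v\ge c]<W$, then there is $\delta>0$ such that efficient trade is impossible at every prior with $\E|\pi-1|<\delta$.
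\item If $F=G$, then the inequality in (i) holds.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow from Theorem \ref{local} and Lemma \ref{limit}. If $F=G$, then $v\ge c$ has probability $\frac12$ under independence, so
\[
\E[v-c\mid v\ge c]=\int2F(1-F)\,dy>\int\min\{F,1-F\}\,dy=W.\qedhere
\]
\end{proof}

Both cases occur in Section 3. With uniform marginals, the average gain is $1/3$ and $W=1/4$. In the second example, as $\eta\to0$, the average gain tends to $1/3$ and $W$ tends to $1/2$.

\section{Genericity of Efficient Trade}

We now consider arbitrary priors. Let $\cP_+$ be the set of priors at which $x_0$ is strictly implementable. Let $\cP_-$ be the set of priors at which some cross-matching is \emph{profitable}, meaning that $J(\pi,x_0,K)>\Gamma(\pi,x_0)$. These sets are disjoint, by Theorem \ref{necessary}.

\begin{theorem}\label{generic}
The sets $\cP_+$ and $\cP_-$ are open, and their union is dense in $\cP$. Thus on an open and dense set of priors, efficient trade is possible if and only if no cross-matching is profitable.
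\end{theorem}

\begin{proof}
The set $\cP_+$ is open by Lemma \ref{limit}. If $K$ is profitable at $\pi$, then so is $(1-s)K+s$ for small $s>0$. Its reporting densities at $\pi$ are at least $s$, so it remains a profitable cross-matching at all nearby priors. Hence $\cP_-$ is open.

Polynomial priors are dense. To see this, approximate $\pi-1$ in $C^1$ by a polynomial, subtract its two marginals, and add back its mean. This operation is continuous in $C^1$, produces zero marginals, and leaves $\pi-1$ unchanged. It therefore suffices to show that each polynomial prior $\pi$ lies in the closure of $\cP_+\cup\cP_-$.

Write $\pi(v,c)=e_B(v)\cdot e_S(c)$, where $e_B$ and $e_S$ are $\R^n$-valued polynomials and $n$ is minimal. The components of $e_i$ are linearly independent. Their span $\cE_i$ contains the constants, because the marginals of $\pi$ equal one. Let $e_i^*$ be the dual basis of $\cE_i$.

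Let ${\cal Y}$ be the set of pairs of measurable functions $y:I_B\to\R^n$ and $z:I_S\to\R^n$ such that $y(v)\cdot e_B\in\cE_B^+$ and $z(c)\cdot e_S\in\cE_S^+$ for all $v$ and $c$. This set is convex, and weakly compact in $L^2$. Such a pair gives the reporting densities $P(v,w)=y(v)\cdot e_B(w)$ and $Q(c,d)=z(c)\cdot e_S(d)$. Before payments, the sum of the two deviation payoffs is $\E[j\pi]$, where
\[
j(v,c)=v\int P(v,w)\,x_0(w,c)\,dF(w)-c\int Q(c,d)\,x_0(v,d)\,dG(d).
\]
For an $n\times n$ matrix $C$, consider the payment $m_C(v,c)=e_B^*(v)\cdot Ce_S^*(c)$. Including this payment, the sum of the deviation payoffs is
\[
L(y,z,C)=\E[j\pi]-\mbox{tr}\big(C^\top(A_y-A_z)\big),\qquad A_y=\int ye_B^\top\,dF,\quad A_z=\int e_Sz^\top\,dG.
\]
By measurable selection, $\max_{\cal Y}L(\cdot,\cdot,C)$ equals $r(u_B,\cE_B)+r(u_S,\cE_S)$ for the mechanism $(x_0,m_C)$. The function $L$ is affine in $C$, and linear and weakly continuous in $(y,z)$. Since ${\cal Y}$ is compact and convex, the minimax theorem (Sion (1958)) gives
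\[
\inf_C\ \max_{\cal Y}L=\max\{\E[j\pi]:(y,z)\in{\cal Y},\ A_y=A_z\}.
\]
If this value is less than $\Gamma(\pi,x_0)$, then $\pi$ is in the closure of $\cP_+$ by Theorem \ref{sufficient}.

Otherwise, take $(y,z)\in{\cal Y}$ with $A_y=A_z=A$ and $\E[j\pi]\ge\Gamma(\pi,x_0)$. Define
\[
K(v,c)=y(v)\cdot e_S^*(c)+e_B^*(v)\cdot z(c)-e_S^*(c)\cdot Ae_B^*(v).
\]
Then $\int Ke_S\,dG=y$ and $\int Ke_B\,dF=z$. So $K$ is a cross-matching with reporting densities $P$ and $Q$, and its payoff is $\E[j\pi]$. We perturb $\pi$ to make it profitable.

Both $K$ and $j$ are finite sums of products of a function of $v$ and a function of $c$. Let $a(v)$ and $b(c)$ be smooth functions, each orthogonal to the constants and to all of these factors in its own variable. For small $|s|$, the function $\pi_s=\pi+s\,ab$ is a prior. At $\pi_s$, the function $K$ has the same reporting densities and the same payoff as at $\pi$, while
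\[
\Gamma(\pi_s,x_0)=\Gamma(\pi,x_0)+s\,\E[a(v)b(c)(v-c)^+].
\]
We can choose $a$ and $b$ so that the last expectation is not zero. Indeed, the eligible functions $a$ supported in the interior of $I_B\cap I_S$ form an infinite-dimensional space. The function $c\mapsto\int a(v)(v-c)^+dF(v)$ on $I_S$ determines such an $a$, since its second derivative is $af$. One of these functions therefore lies outside the finite-dimensional space to which $b$ must be orthogonal, and some eligible $b$ is not orthogonal to it. For small $s$ of the appropriate sign, $\pi_s\in\cP_-$.
\end{proof}

\begin{corollary}
If $F=G$, then $\cP_+$ and $\cP_-$ are both nonempty.
\end{corollary}

\begin{proof}
Corollary \ref{threshold}(iii) and Theorem \ref{local}(ii) show that $\cP_+$ is nonempty. For $\cP_-$, let $k$ be a smooth positive function of period one with $\int_0^1k=1$. Then
\[
\pi(v,c)=k\big(F(v)-F(c)-\tfrac13\big),\qquad K(v,c)=k\big(F(v)-F(c)-\tfrac12\big)\,{\bf 1}\{v>c\}
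\]
are a prior and a cross-matching. Let $k$ concentrate at the integers. In the integral defining $J$, the quantiles of $(c,d,w,v)$ then concentrate on $(y,\,y+\frac16,\,y+\frac13,\,y+\frac12)$, for $0<y<\frac12$. In particular, $w>d$ in the limit. So $J(\pi,x_0,K)\to A(\frac12)$ and $\Gamma(\pi,x_0)\to A(\frac13)$, where
\[
A(\delta)=\int_0^{1-\delta}\big[F^{-1}(y+\delta)-F^{-1}(y)\big]\,dy.
\]
Since $A'(\delta)=F^{-1}(1-\delta)-F^{-1}(\delta)>0$ for $\delta<\frac12$, the cross-matching is eventually profitable.
\end{proof}

\section{Discussion and Extensions}

When small correlation cannot restore efficiency, Theorem \ref{local} still determines how much it can achieve. Define the second best at $\pi$ by
\[
{\rm SB}(\pi)=\sup\{\Gamma(\pi,x):x\mbox{ is implementable at }\pi\}.
\]

\begin{theorem}
Let $\tau^*$ be the least $\tau\ge0$ such that $\E[v-c\mid v-c\ge\tau]\ge W$. Then
\[
\limsup_{\pi\to1}\ {\rm SB}(\pi)=\E[(v-c)\,x_{\tau^*}].
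\]
This holds for convergence in total variation and for convergence in $C^1$. It continues to hold if only smooth, strictly affiliated priors are allowed.
\end{theorem}

\begin{proof}
Let $\Psi(\tau)=\E[(v-c-W)x_\tau]$. Since $0<\mu<1$, we have $0<W<\max I_B-\min I_S$. So under independence, $v-c$ has a positive density on a neighborhood of $[0,W]$. Hence $\Psi$ is continuous and strictly increasing on $[0,W]$, and $\Psi(W)>0$. It follows that $\tau^*<W$, and that $\Psi(\tau^*)=0$ if $\tau^*>0$.

For $\tau\in(\tau^*,W)$ we have $\Psi(\tau)>0$. Applying Theorem \ref{local}(ii) and letting $\tau\downarrow\tau^*$ gives the lower bound.

For the upper bound, let $\lambda=\tau^*/(W-\tau^*)$. Then $\lambda\Psi(\tau^*)=0$, and
\[
(v-c)+\lambda(v-c-W)=(1+\lambda)(v-c-\tau^*).
\]
Therefore every rule $x$ satisfies
\[
\E[(v-c)x]+\lambda\,\E[(v-c-W)x]\le(1+\lambda)\,\E(v-c-\tau^*)^+=\E[(v-c)x_{\tau^*}].
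\]
If $x$ is implementable at $\pi$, Theorem \ref{local}(i) now gives $\Gamma(\pi,x)\le\E[(v-c)x_{\tau^*}]+O(\E|\pi-1|)$, uniformly in $x$.
\end{proof}

All of our results also apply to two agents who must decide whether to build a public good and cover its cost exactly. If their values are $v_1$ and $v_2$ and the cost is $\kappa$, set $v=v_1$ and $c=\kappa-v_2$, and let $m$ be the first agent's contribution. The two payoffs are then $vx-m$ and $m-cx$, as in (\ref{payoffs}).

The results have limits. In the boundary case $\E[v-c\mid v\ge c]=W$, the last theorem shows that the first-best gains can be approached, but we do not determine whether they are attained at priors near independence. Theorem \ref{generic} leaves out a nowhere dense set of priors. Finally, as with other constructions based on side bets, our payments are of order $1/\varepsilon$ when the correlation is of order $\varepsilon$, and they rely on risk neutrality and on participation being decided at the interim stage. The negative results continue to hold when limited liability or ex post participation constraints are added.

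\begin{thebibliography}{99}

\bibitem{CM85} Cr\'emer, J., and R. McLean (1985): ``Optimal Selling Strategies under Uncertainty for a Discriminating Monopolist when Demands Are Interdependent,'' \emph{Econometrica}, 53, 345--361.

\bibitem{CM88} Cr\'emer, J., and R. McLean (1988): ``Full Extraction of the Surplus in Bayesian and Dominant Strategy Auctions,'' \emph{Econometrica}, 56, 1247--1257.

\bibitem{ACG} d'Aspremont, C., J. Cr\'emer, and L.-A. G\'erard-Varet (1990): ``Incentives and the Existence of Pareto-Optimal Revelation Mechanisms,'' \emph{Journal of Economic Theory}, 51, 233--254.

\bibitem{AGV} d'Aspremont, C., and L.-A. G\'erard-Varet (1979): ``Incentives and Incomplete Information,'' \emph{Journal of Public Economics}, 11, 25--45.

\bibitem{DS} Dobzinski, S., and A. Shaulker (2024): ``Bilateral Trade with Correlated Values,'' \emph{Proceedings of the 56th ACM Symposium on Theory of Computing}; arXiv:2308.09964.

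\bibitem{Fi} Fillmore, P. A. (1969): ``On Similarity and the Diagonal of a Matrix,'' \emph{American Mathematical Monthly}, 76, 167--169.

\bibitem{Gr} Gresik, T. A. (1991): ``Efficient Bilateral Trade with Statistically Dependent Beliefs,'' \emph{Journal of Economic Theory}, 53, 199--205.

\bibitem{KNPW} Kattwinkel, D., A. Niemeyer, J. Preusser, and A. Winter (2022): ``Eliciting Information from Opposing Factions,'' arXiv:2205.10910; earlier title ``Mechanisms without Transfers for Fully Biased Agents.''

\bibitem{KS} Kosenok, G., and S. Severinov (2008): ``Individually Rational, Budget-Balanced Mechanisms and Allocation of Surplus,'' \emph{Journal of Economic Theory}, 140, 126--161.

\bibitem{KW} Kosmopoulou, G., and S. R. Williams (1998): ``The Robustness of the Independent Private Value Model in Bayesian Mechanism Design,'' \emph{Economic Theory}, 12, 393--421.

\bibitem{LHB} Le, T., S. H\"am\"al\"ainen, and C. Barilla (2026): ``The Fiscal Limits of Efficient Trade,'' arXiv:2610.34460.

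\bibitem{LQRW} Liu, Z., Y. Qin, Z. Ren, and Z. Wang (2026): ``Second-Best Bilateral Trade is $1/2$ Efficient,'' arXiv:2606.03849.

\bibitem{Ma} Matsushima, H. (2007): ``Mechanism Design with Side Payments: Individual Rationality and Iterative Dominance,'' \emph{Journal of Economic Theory}, 133, 1--30.

\bibitem{MR} McAfee, R. P., and P. J. Reny (1992): ``Correlated Information and Mechanism Design,'' \emph{Econometrica}, 60, 395--421.

\bibitem{MS} Myerson, R. B., and M. A. Satterthwaite (1983): ``Efficient Mechanisms for Bilateral Trading,'' \emph{Journal of Economic Theory}, 29, 265--281.

\bibitem{RO} Rahman, D., and I. Obara (2010): ``Mediated Partnerships,'' \emph{Econometrica}, 78, 285--308.

\bibitem{Si} Sion, M. (1958): ``On General Minimax Theorems,'' \emph{Pacific Journal of Mathematics}, 8, 171--176.

\end{thebibliography}
\end{document}
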